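\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\C{\mathbb C}
\def\bC{{\overline{\C}}}
\def\inter{\operatorname{int}}
\newtheorem{lem}{Lemma}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\title{Meromorphic functions with many completely invariant domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
For every $N$ with $2\leq N\leq\infty$ we construct a meromorphic function
whose Fatou set consists of exactly $N$ completely invariant attracting
basins and whose Julia set is not locally connected. This disproves the
conjecture that a meromorphic function has at most two completely invariant
domains. It also shows that the Jordan curve theorem of Bergweiler and
Eremenko for functions with two such domains becomes false when infinitely
many singular values are allowed.
\end{abstract}
\maketitle

\section{Introduction and main result}

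Let $f$ be meromorphic in the plane $\C$, and neither constant nor a
M\"obius transformation. We write $J\subset\C$ for its Julia set and refer
to \cite{Ber} for the basic facts about the iteration of such functions.

A component $D$ of the Fatou set is called a {\em completely invariant
domain} if $f^{-1}(D)=D$. A rational function has at most two such domains,
and if it has two, they are the two sides of a Jordan curve. It has been
conjectured that the bound two holds for all meromorphic functions; see
\cite[p.~608]{BKL}, \cite[Question~6]{Ber} and \cite[\S1]{BE}.

Baker, Kotus and L\"u \cite[Theorem~4.5]{BKL} proved this for functions
with finitely many singular values. Suppose that such a function has two
completely invariant domains. Then there are no other Fatou components, by
a theorem of Cao and Wang \cite{CW}. Bergweiler and Eremenko \cite{BE}
showed that the two domains are attracting or parabolic basins, that they
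contain all singular values, and that $J\cup\{\infty\}$ is a Jordan curve.
They also gave an example with infinitely many singular values in which one
of these values lies in $J$, but in that example $J$ is still a line.

Little was known for general functions. Nayak and Zheng \cite{NZ} confirmed
the conjecture for certain functions with omitted values. Rempe-Gillen and
Sixsmith \cite{RS} showed that its topological version fails: there are
infinitely many disjoint simply connected domains whose preimages under
$z+\tan z$ are connected. These domains are not Fatou components, and the
dynamical question remained open. We settle it as follows.

\begin{thm}
Let $N\in\{2,3,\dots\}\cup\{\infty\}$. There is a transcendental
meromorphic function such that
\begin{itemize}
\item[$(i)$] its Fatou set has exactly $N$ components,
\item[$(ii)$] each component is completely invariant and is the basin of an
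attracting fixed point,
\item[$(iii)$] $J$ is not locally connected; in particular,
$J\cup\{\infty\}$ is not a Jordan curve.
\end{itemize}
\end{thm}

Thus neither the bound two nor the theorem of Cao and Wang extends to all
meromorphic functions. The Jordan curve theorem of \cite{BE} does not
extend even to functions whose Fatou set consists of just two completely
invariant attracting basins.

The $N$ domains are simply connected, and each has $J$ as its boundary
\cite[Lemmas~4.2 and~4.3]{BKL}. For $N\geq3$ the whole Julia set, together
with $\infty$, is therefore a Lakes of Wada continuum. Such continua were
obtained as boundaries of wandering domains by Mart\'i-Pete, Rempe and
Waterman \cite{MRW1}.

Our functions have infinitely many poles. Whether a transcendental entire
function can have two completely invariant domains is not decided here; see
\S\ref{remarks}.

The function is built by successive Runge approximation, a method that goes
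back in dynamics to Eremenko and Lyubich \cite{EL}; for rational
approximants see \cite{MRW2}. Bishop and Lazebnik \cite{BL} proved versions
of Runge's theorem with control of the critical values. We need control of
a similar kind and obtain it from Faber polynomials. The idea of joining
preimages by thin channels which wind around the other domains comes from
\cite{RS}. The main new point is that the channels can be made compatible
with the dynamics (Lemmas~\ref{traces} and~\ref{strands}).

\section{Proof of the Theorem}

Let $K=\{z:|z|\leq R\}$ and $\Omega=\bC\setminus K$. Let $f$ be a
nonconstant rational function with distinct attracting fixed points
$a_1,\dots,a_m\in\inter K$; the multiplier $0$ is allowed. Put
$$W=\bigcup_{n\geq0}f^{-n}(\Omega),\qquad X=\bC\setminus W.$$
Let $B_j$ be the component containing $a_j$ of the set
$$\{z\in K: |f^n(z)|<R \text{ for all } n\geq1,\ f^n(z)\to a_j\},$$
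and let $B=B_1\cup\dots\cup B_m$. These sets depend only on $f|_K$. The set
$X$ is compact and forward invariant, and $B_j$ is relatively open in $K$.
Every compact subset of $B_j$ lies in the relative interior of a {\em
trap}, that is, of a compact connected set $C\subset B_j$ with
$a_j\in C$ and $f(C)\subset\inter C$.

We call the pair $(f,K)$, with these fixed points, {\em admissible} if
\begin{itemize}
\item[(A1)] every $B_j$ meets $\partial K$;
\item[(A2)] $f$ has no pole on $\partial K$, and
$f(\partial K)\subset\Omega\cup B$;
\item[(A3)] $f(c)\in W\cup B$ for every critical point $c\in K$;
\item[(A4)] $W$ is connected;
\item[(A5)] the components $X_j$ of $X$ which contain the $a_j$ are
distinct.
\end{itemize}
Let $S$ consist of $f(\partial K)$ and the critical values of $f|_K$. Paths
and homotopies which avoid $S$ can be lifted to $K$. Let $P$ be the finite
set formed by the critical values of $f|_K$ in $W$ and their iterates, up
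to and including the first iterate in $\Omega$. Then
$S\cap K\subset B\cup P$, and each $S\cap B_j$ is compact. The set
$S\cap\partial K$ is finite, since otherwise $|f|=R$ on $\partial K$,
contrary to (A1).

The inductive step is the following result, proved in \S\ref{step}.
Objects with a star belong to the pair $(f^*,K^*)$.

\begin{prop}
Let $(f,K)$ be admissible, $m^*\in\{m,m+1\}$ and $\epsilon>0$. Let
$1\leq i\leq m$, and let $z_0\in\inter K$ satisfy
$f(z_0)\in B_i\setminus\partial K$. Let finitely many open discs in $K$ be
given, each of which meets $W$. Then there is an admissible pair
$(f^*,K^*)$ with $m^*$ fixed points and $R^*>R+1$ such that
\begin{itemize}
\item[$(a)$] $|f^*-f|<\epsilon$ on $K$, $|a_j^*-a_j|<\epsilon$ for
$j\leq m$, and $f^*$ has a pole in $K^*\setminus K$;
\item[$(b)$] $z_0\in B_i^*$;
\item[$(c)$] each of the discs contains two points of $W^*$ which are
separated in $K$ by a crosscut of $K$ lying in $B_i^*$.
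\end{itemize}
\end{prop}

In particular, each of the discs meets $B_i^*$. We also need a lemma to
exclude further Fatou components.

\begin{lem}\label{dense}
If $(f,K)$ is admissible, then every open disc in $K$ meets $W$ or contains
a point whose orbit stays in $\inter K$ and tends to some $a_j$.
\end{lem}

\begin{proof}
The orbit of an open subset of $X$ stays in $\inter K$. So it suffices to
show that the compact set $\Lambda$ of points of $X$ which are not
attracted to any $a_j$ has no interior.

Let $Z$ be the union of $P$ and of traps containing the sets $S\cap B_j$.
Put $O=\inter K\setminus Z$ and $O_1=K\cap f^{-1}(O)$. Then
$\Lambda\subset O_1\subset O$, and $f$ maps each component of $O_1$ as a
covering onto a component of $O$. Every component of $O$ has a boundary
point in a trap, and points close to a trap are not in $O_1$. Hence no
component of $O_1$ is a component of $O$. By the Schwarz--Pick lemma, $f$
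expands the hyperbolic metric of $O$ uniformly on $\Lambda$. Thus
$(f^n)'\to\infty$ on $\Lambda$. This is impossible on an open set where the
iterates are bounded.
\end{proof}

\begin{proof}[Proof of the Theorem]
The pair formed by $f_0(z)=z/2$ and the closed unit disc is admissible,
with $m=1$. We apply the Proposition repeatedly to obtain pairs
$(f_n,K_n)$, increasing $m$ as long as $m<N$. Unless specified otherwise,
we take $z_0=a_i$ and no discs. If the numbers $\epsilon$ are summable,
then $f_n$ converges locally uniformly to a meromorphic function $f$ with
infinitely many poles.

Suppose that at some stage a compact set lies in $B_j$. Then every function
close enough to $f_n$ on $K_n$ has an attracting fixed point near $a_j$
whose immediate basin contains this set. A point as in Lemma~\ref{dense}
likewise stays in the basin. So after each step we can {\em protect}
finitely many such sets and points, by taking all later $\epsilon$ so small
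that $f$ has these properties. We protect a small disc around each fixed
point when it first appears. Then $f$ has $N$ distinct attracting fixed
points; let $D_j$ be their immediate basins. We interleave three kinds of
steps.

\smallskip
{\bf 1}. For each $j$ and each point $z$ with rational coordinates, we
reserve infinitely many steps in which we take $i=j$ and $z_0=z$, provided
this is allowed, and then protect $z$.

Suppose that $f(z)\in D_j$. A path in $D_j$ from $f(z)$ to the fixed point
has an orbit with compact closure in $\C$. Hence the choice $z_0=z$ is
allowed for all large $n$, and so $z\in D_j$. Thus $D_j$ contains a dense
subset of the open set $f^{-1}(D_j)$, which lies in the Fatou set. It
follows that $f^{-1}(D_j)=D_j$. This proves $(ii)$, once we know that there
are no other components.

\smallskip
{\bf 2}. For each disc with rational centre and radius we reserve a step at
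which it lies in $K_n$. By Lemma~\ref{dense} and part $(c)$ of the
Proposition, we can protect a point of this disc. Hence the union of the
$D_j$ is dense in $\C$. This proves $(i)$.

\smallskip
{\bf 3}. Once $m\geq2$, the segment $[a_1,a_2]$ meets $W$, by (A5). For
infinitely many $n$ we take a disc $\Delta_n$ of diameter less than $1/n$
around such a point, apply the Proposition with $i=2$, and protect the
crosscut $\sigma_n$ of $K_n$ given by $(c)$. In the next step we apply it
with $i=1$ to small discs around the two points given by $(c)$, and protect
a point of the new set $B_1$ in each of them.

Then $\sigma_n\subset D_2$, and $\Delta_n$ contains points of $D_1$ on both
sides of $\sigma_n$. Hence it contains points of $J$ on both sides of
$\sigma_n$, and these cannot be joined in $J\cap K_n$. The discs $\Delta_n$
accumulate at a finite point, at which $J$ is not locally connected. This
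proves $(iii)$.
\end{proof}

\section{Proof of the Proposition}\label{step}

We shall draw a system of arcs with {\em colours} $0,1,\dots,m$. The arcs
of colour $j\geq1$ will lie in $B_j^*$, and those of colour $0$ in $W^*$.
Outside $K$ we can prescribe $f^*$ on the arcs almost at will. Inside $K$
we cannot, so the system must contain the $f$-images of its own parts in
$K$. We construct it in parts 1--4, and construct $f^*$ in parts 5--7.

\medskip\noindent
{\bf 1. The point $z_0$.} Note that $z_0\in X$.

\begin{lem}\label{island}
If $z_0\in X_i$, then $z_0$ can be joined to $a_i$ by a path in
$K\cap f^{-1}(B_i)$.
\end{lem}

\begin{proof}
By (A4), $X_i$ does not separate the plane. By (A5), it is disjoint from
the compact set $(S\cap K)\setminus B_i$. So $X_i$ has a relative
neighbourhood $Y$ in $K$ which is a closed Jordan domain with piecewise
analytic boundary and satisfies $S\cap Y\subset B_i$. Choose a compact
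connected set $C\subset B_i$ with piecewise analytic boundary whose
relative interior contains $S\cap Y$, $a_i$ and $f(z_0)$.

Since $f(X_i)\subset X_i$, the points $z_0$ and $a_i$ lie in one component
of $K\cap f^{-1}(Y)$. This set is bounded by finitely many analytic arcs,
so they are joined in it by a path $\gamma$. As $Y$ is simply connected and
$C$ is connected, each excursion of $f\circ\gamma$ from $C$ can be deformed
into $C$ within the closure of $Y\setminus C$. These homotopies avoid $S$.
Their lifts move $\gamma$ into $K\cap f^{-1}(C)$.
\end{proof}

We call the points of $(B_j\cap\partial K)\setminus S$ the {\em doors} of
colour $j$.

Suppose now that $z_0\notin X_i$, and let $X_0$ be the component of $X$
containing $z_0$. It differs from all $X_j$, because $f(X_j)\subset X_j$.
Join $f(z_0)$ to a door $d$ by an arc in $B_i\cap\inter K$ which passes
through no critical value. Lift this arc from $z_0$, stopping if the lift
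reaches $\partial K$, and let $x\in X_0$ be the end of the lift. Either
$x\in\partial K$ and $f(x)\in B_i\setminus\partial K$, or $x\in\inter K$
and $f(x)=d$. In both cases $x$ is accessible from $W$: along a radial
segment in $\Omega$, or along a lift of one.

If $z_0\in X_i$, then $X_0$, $x$ and the curve $\mu$ below are omitted.

\medskip\noindent
{\bf 2. The curves and their traces.} By (A4) there is a compact connected
set $\Sigma\subset W$, bounded by smooth Jordan curves, such that
$X_0,\dots,X_m$ lie in distinct components $H_0,\dots,H_m$ of its
complement. We may assume that $\inter\Sigma$ contains $\infty$, the poles
of $f$ in $K$, and a point of each given disc. We draw the following smooth
simple {\em curves}.
\begin{itemize}
\item For $1\leq j\leq m$, the curve $\rho_j$ of colour $j$ starts at a
door of colour $j$, runs radially to $\partial H_j$, and then in $\Sigma$
to $\infty$. The curve $\rho_i$ passes through all given discs.
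\item The curve $\mu$ of colour $i$ starts at another door of colour $i$,
runs radially to $\partial H_i$, then in $\Sigma$ to $\partial H_0$, and
then in $H_0\cap W$ to $x$.
\item For $1\leq j\leq m$, the curve $\lambda_j$ of colour $0$ runs in
$\Sigma$ from $\infty$ to $\infty$, closely around $H_j\cup\rho_j$. It
separates $a_j$ from the other fixed points.
\item For each pole $q\in K$, the curve $\pi_q$ of colour $0$ runs in
$\Sigma$ from $\infty$ to $q$.
\end{itemize}
The curves $\rho_j$ and $\mu$ do not disconnect $\Sigma$. So all curves can
be chosen disjoint in $\C$, except that $\mu$ meets $\lambda_i$ at one
point of $\Omega$. This point is left untouched until part~4, and it is not
counted as a crossing below.

A {\em passage} of an arc is a component of its intersection with $K$ which
is not a point. The images of the passages of the curves are called {\em
traces}, and so are the images of the passages of traces. The latter,
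together with all traces derived from them, are the {\em descendants} of
the trace in question. Traces are regarded as parametrized arcs. Apart from
the doors and $x$, the points of the curves leave $K$ after a bounded
number of iterations.

By a small perturbation we put the curves in general position. Then there
are finitely many traces. The curves and traces avoid $P$, except possibly
at ends at $\infty$ or at poles, and they are transversal to $\partial K$
and to $f(\partial K)$. They meet each other and themselves in finitely
many transversal double points, the {\em crossings}, none of which is an
end or lies on $\partial K$. The only traces which reach $\infty$ are those
of the last passages of the $\pi_q$. We take all curves and traces to be
radial near $\infty$.

Choose $R^*>R+1$ so large that $\inter K^*$ contains $f(\partial K)$,
$P\cap\C$, and all curves and traces except these radial ends. Cut off the
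curves at $\partial K^*$, and remove from $\pi_q$ the final piece which is
mapped into $\Omega^*$.

By (A2), the image of an end of a passage on $\partial K$ lies in $\Omega$.
We call it a {\em free end} of the trace. Every trace has a free end, and
the only other ends are $d$ and points of $\partial K^*$.

\medskip\noindent
{\bf 3. Removing the crossings.} Let $\gamma\subset W$ be an arc starting
at a point $y$ of an arc $\beta$. To {\em push} $\beta$ along $\gamma$
means to replace a very short piece of $\beta$ around $y$ by a {\em
finger}: an arc which runs closely along $\gamma$, turns around its end,
and returns on the other side. This is a homotopy in $W$.

Suppose that $\gamma$ avoids $P$ and is transversal to $f(\partial K)$, and
that $y=f(y_1)$, where $y_1$ lies on a passage $\beta_1$ which is mapped
into $\beta$. Let $\gamma_1$ be the lift of $\gamma$ from $y_1$, stopped
just after it first leaves $K$, if it does. We then also push $\beta_1$
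along $\gamma_1$, in such a way that the part of the new finger in $K$ is
mapped into the finger of $\beta$. If $y_1$ in turn lies in the image of a
passage, we lift $\gamma_1$ to an arc $\gamma_2$, and so on. By (A2),
$\gamma_1$ does not meet $f(\partial K)$, so $\gamma_2,\gamma_3,\dots$ stay
in $K$. We call this {\em lifting the push}.

\begin{lem}\label{traces}
After finitely many pushes of the curves, the curves and their traces have
no crossings.
\end{lem}

\begin{proof}
Suppose there is a crossing. The curves do not cross each other, so there
is a trace $\alpha$ which has a crossing while its descendants have none.
Let $y$ be the crossing on $\alpha$ nearest to a chosen free end. Let
$\gamma$ be the part of $\alpha$ from $y$ to that end, and let $\beta$ be
the other branch through $y$. We have $y\in\Omega$, for otherwise $f(y)$
would be a crossing on a descendant of $\alpha$.

Push $\beta$ along $\gamma$, and lift the push until one of the curves has
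been pushed. The traces of the new curves are the old ones with their
fingers, together with the descendants coming from the finger of $\beta$.
If $\gamma_1$ leaves $K$, the finger of $\beta$ is cut short and $\beta$
splits into two traces. In either case the crossing $y$ has disappeared.
The new descendants run closely parallel to descendants of $\alpha$, so
they have no crossings.

It remains to consider the lifted fingers. If $\gamma_1$ meets a passage
after its initial point, then $\gamma$ meets the trace of this passage. By
the choice of $y$ this trace is $\alpha$, and so $\gamma_1$ runs along the
passage from the start. In that case $y_1$ was a crossing, and the push
merely moves it to the tip of the finger. In the other case the finger
crosses nothing. The same argument applies to $\gamma_2,\gamma_3,\dots$ in
turn.

Thus the number of crossings has decreased, and the curves still do not
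cross each other. Thin fingers preserve general position, so we can repeat
the procedure.
\end{proof}

\noindent
{\bf 4. Attaching the traces.} The {\em roots} of colour $j\geq1$ are the
doors of that colour, and the roots of colour $0$ are the points of
$\partial K^*$. An arc is {\em rooted} if one of its ends is a root of its
colour.

\begin{lem}\label{strands}
There is a finite family of smooth simple arcs in $K^*$, called strands,
each with a colour and a level $k\in\{0,\dots,s\}$, which avoid $P$, are
transversal to $\partial K$ and $\partial K^*$, and have the following
properties.
\begin{itemize}
\item[(S1)] The curves, modified by pushes, are strands of level $0$. If
$\mu$ is present, a short piece of $\lambda_i$ around its intersection with
$\mu$ is removed.
\item[(S2)] Every passage of a strand is mapped by $f$ diffeomorphically
into a rooted strand of the same colour and of higher level. The latter
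extends beyond the images of the ends of the passage on $\partial K$.
\item[(S3)] Every strand of nonzero colour is rooted and is the middle line
of a thin rectangle, its band, whose interior meets no other strand. The
two long sides of the band are strands of colour $0$, slightly shortened
next to doors and next to $x$. The sides of $\rho_j$ end on $\partial K^*$.
The sides of $\mu$ are joined to $\partial K^*$ by the two halves of
$\lambda_i$. In all other bands the two sides are joined around the tip.
\item[(S4)] Apart from these junctions the strands are disjoint. An end of
a strand on $\partial K$ is a door of its colour or the point $x$.
\end{itemize}
\end{lem}

\begin{proof}
Number the traces $\tau_1,\dots,\tau_s$ so that descendants come later.
Surround the curves and traces by thin closed strips, foliated by parallel
arcs and disjoint except where $\mu$ meets $\lambda_i$. In the strip $N_k$
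of $\tau_k$ choose a thinner strip $N_k'$ which extends a little beyond the
free ends of $\tau_k$, but not as far as $N_k$. Let $\Pi_k$ be the
rectangle which $K$ cuts from the strip around the passage whose image is
$\tau_k$. Choosing the strips in reverse order, we achieve that $f$ maps
$\Pi_k$ injectively into $N_k'$, and leaves into leaves. The parts of $N_k$
which run through $K$ are rectangles $\Pi_l$ with $l>k$.

The strands of level $0$ are the curves and the sides of bands around the
$\rho_j$ and $\mu$, taken along leaves. The strands of level $k$ are added
in step $k$. Call a passage {\em served} if (S2) holds for it. Before step
$k$ the following will be true:
\begin{itemize}
\item[$(*)$] No strand meets a strip $N_l'$ with $l\geq k$. Each passage
either lies on a leaf of some $\Pi_l$ with $l\geq k$, or is served and
disjoint from all these rectangles.
\end{itemize}

In step $k$, the images of the passages in $\Pi_k$ lie on distinct leaves
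of $N_k'$. We declare these leaves to be strands of level $k$, with the
colours of the passages. If $\tau_k$ ends at $d$, we shorten the two leaves
of colour $0$ so that they do not reach $\partial K$. We now attach the new
strands to roots, one at a time.

{\em The link.} Let $\alpha$ be a new strand which is not yet rooted. We
join an unused root of its colour to an end of $\alpha$ near a free end of
$\tau_k$ by a simple arc in $K^*$, the {\em link}. To find it, take an arc
in $\Omega$. Wherever this arc meets a strip $N_l'$ with $l\geq k$, replace
it by a detour which closely follows the boundary of $N_l'$ around a free
end. Then the link avoids these strips, and its passages lie on unused
leaves of rectangles $\Pi_l$ with $l>k$. It meets other strands only in
$\Omega$. We take it transversal to them and to $f(\partial K)$, and
disjoint from $P$.

One more condition on the link serves to preserve the bands. Consider the
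bands and the rectangles $N_l'$, $\Pi_l$ and $f(\Pi_l)$ with $l<k$. We call
them {\em ribbons}, and deform them along with the strands in every push.
All strands in a ribbon run lengthwise, and where two ribbons overlap, one
runs lengthwise inside the other. The ends of the link lie outside the
ribbons. So we may choose the link to meet a ribbon only by crossing it
from one long side to the other.

{\em The pushes.} Take the intersections $y$ of the link with other strands
in order, beginning with the one nearest to $\alpha$. Let $\gamma$ run from
$y$ along the link and $\alpha$ to the other end of $\alpha$. Push the
strand through $y$ along $\gamma$, with a finger that is thinner than the
previous ones and follows leaves in $K$. If $y$ lies in the image of a
served passage, lift the push. This time the pushed strand keeps its whole
finger, even if $\gamma_1$ leaves $K$.

We claim that $\gamma_1$ meets no rectangle $\Pi_l$ with $l\geq k$.
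Otherwise $\gamma$ meets $N_l'$, so $l=k$, and $\gamma_1$ runs along the
leaf of $\Pi_k$ which is mapped into $\alpha$. Following $\gamma_1$
backwards, we see that it enters this leaf through an end on $\partial K$,
coming from outside $K$. But $\gamma_1$ was stopped on first leaving $K$.

Nor does $\gamma_1$ meet any other passage after its initial point. Such a
passage would be served, and $\gamma$ would meet its image; but no
intersections are left on $\gamma$. Thus $\gamma_1$ avoids all strands and
all strips $N_l'$ with $l\geq k$. The same two arguments now apply to
$\gamma_2,\gamma_3,\dots$ in turn. Hence the lifted fingers create no
intersections, and served passages remain served.

Since the link crosses each $f(\Pi_l)$ with $l<k$ from side to side, its
lifts cross $\Pi_l$, and all ribbons in it, from side to side. The same
then holds for the further lifts. So every ribbon is pushed as a whole. The
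stated properties of the ribbons persist, and bands remain bands.

The link and $\alpha$ now form a rooted strand which meets no other strand.
If its colour is not $0$, we surround it by a band inside all the fingers
just made, and give level $k$ to the sides. We do the same for a new strand
of nonzero colour which was rooted from the start.

At the end of step $k$ the passages in $\Pi_k$ are served. The passages of
the new strands, and of the fingers along them, lie on leaves of rectangles
$\Pi_l$ with $l>k$. So $(*)$ holds for $k+1$. After step $s$ all passages
are served.
\end{proof}

Each push replaces only a very short piece of an arc, so we may assume that
$\rho_i$ still passes through the given discs.

If $m^*=m+1$, we add a short radial segment $\rho_{m+1}$ which ends on
$\partial K^*$, away from the strands, $P$ and $f(\partial K)$. It has
colour $m+1$ and level $0$, and we call its inner end $a_{m+1}$. We
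surround it by a band, whose sides form a strand $\lambda_{m+1}$ of colour
$0$.

\medskip\noindent
{\bf 5. A model for $f^*$.} Let $I$ be a union of short closed arcs in
$B\cap\partial K$ which meets no strand and contains
$f(\partial K)\cap\partial K$ in its interior. For small $\eta>0$ we add
{\em walls}, to which we give level $-1$. They are the circles
$|z|=R+\eta$ and $|z|=R^*$, and the radial segments from the ends of the
arcs of $I$ to the first circle. Sides of bands which end in $\Omega$ next
to $\partial K$ are prolonged to the first circle.

Let $\Gamma$ be the union of the strands and walls. Then $K\cup\Gamma$ is
connected, so the components of $K^*\setminus(K\cup\Gamma)$, the {\em
faces}, are simply connected. A face is {\em thin} if it borders
$\partial K\setminus I$, and {\em thick} otherwise. For small $\eta$, the
closures of the thin faces avoid $f(\partial K)$, and every finite point of
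$P\cap\Omega$ lies in a thick face.

Put $a_0=2R^*$. Continue each rooted strand of colour $j\leq m$ beyond its
root by an arc leading to $a_j$, in $B_j$ if $j\geq1$ and in $\Omega^*$ if
$j=0$. These arcs are not part of $\Gamma$. We define a smooth function
$\varphi$ on $\Gamma$ as follows.
\begin{itemize}
\item On the passages, $\varphi=f$. On the rest of a strand of colour $j$
we put $\varphi=a_j$, except on a short piece next to each point $y$ where
the strand meets $\partial K$. There $\varphi$ is a path which continues
$f$ smoothly and leads to $a_j$. If $y$ is an end of a passage, this path
runs in the strand given by (S2) and its continuation. If $y$ is a door or
$y=x$, it runs in $B_j\setminus\partial K$.
\item On the walls we put $\varphi=a_0$, except on short {\em transition
intervals}, disjoint from $f(\partial K)$, next to the strands of nonzero
colour and next to $\partial K$. There $\varphi$ is a path which starts at
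$a_j$, or continues $f$, and runs in $B_j$ to the door of $\rho_j$. It then
follows $\rho_j$, and runs in $\Omega^*$ to $a_0$. For $j=m+1$ it begins
directly with $\rho_j$.
\end{itemize}
We take $\varphi$ constant near the points where two arcs of $\Gamma$ meet.

For $1\leq j\leq m$ choose a trap $C_j$ whose relative interior contains
$S\cap B_j$, $I\cap B_j$ and the arcs in $B_j$ just used. For $j=i$ it
should also contain the image of the path from $z_0$ found in part~1.
Choose a compact neighbourhood $U\subset\inter K^*$ of $f(\partial K)$
which avoids the transition intervals and the closures of the thin faces,
and meets $K$ only in the relative interiors of the $C_j$.

There is a smooth function $\tilde g$ near $K\cup\Gamma$ which equals $f$
on $K$ and $\varphi$ on $\Gamma$, and satisfies $\bar\partial\tilde g=0$ on
$K\cup\Gamma$. Indeed, in coordinates $z(t,r)$ in which an arc of $\Gamma$
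is given by $r=0$, one can take
$$\tilde g(z(t,r))=\varphi(t)+r\,\frac{z_r(t,0)}{z_t(t,0)}\,\varphi'(t).$$
Near $\partial K$ one applies this formula to $\varphi-f$, with
$\partial K$ as a coordinate line, and adds $f$. The pieces are glued by a
partition of unity.

Fix $M$ large compared with the Lipschitz constant of $\tilde g$ near
$\Gamma\cup\partial K$, and let $w>0$ be small. The {\em tube} of a strand
or wall of level $k$ is its closed $M^kw$-neighbourhood. Let $E$ be the
part in $K^*$ of the union of the tubes and the closed
$(w/M)$-neighbourhood of $K$.

In the $2M^sw$-neighbourhood $V$ of $K\cup\Gamma$ we have
$\bar\partial\tilde g=O(w)$, and $V\setminus K$ lies within $O(w)$ of
finitely many smooth arcs. Hence
$$u(z)=\frac1\pi\iint_{V\setminus K}
\frac{\bar\partial\tilde g(t)}{z-t}\,dA(t)=O\left(w^2\log\frac1w\right)=o(w).$$
The function $g=\tilde g-u$ is meromorphic in $V$.

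For $1\leq j\leq m^*$ let $G_j$ be the union of the tubes of colour $j$
and, if $j\leq m$, the closed $(w/M)$-neighbourhood of $C_j$. Let $G_0$ be
the union of $\Omega^*$ and the tubes of colour $0$. Let $G$ be the
interior of $G_0\cup\dots\cup G_{m^*}$. For small $w$, the choice of
$\varphi$ and $M$ gives the following.
\begin{itemize}
\item A tube of colour $j\leq m$ is mapped by $g$ into the interior of the
union of the tubes of colour $j$ and higher level with $C_j$, or with
$\Omega^*$ if $j=0$.
\item The $(w/M)$-neighbourhood of $C_j$ is mapped into $\inter C_j$.
\item The tube of $\rho_{m+1}$ is mapped to within $o(w)$ of $a_{m+1}$.
\item The tubes of the walls are mapped into $G$, and their images meet
$K^*$ only in the $G_j$ with $j\geq1$.
\end{itemize}
The sets $G_j\cap K^*$ with $j\geq1$ are connected. Consequently every
rational function $f^*$ which is close enough to $g$ on $E$ has attracting
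fixed points $a_j^*$ near the $a_j$, and satisfies
\begin{equation}\label{good}
G_0\subset W^*,\qquad G_j\cap K^*\subset B_j^*\quad(1\leq j\leq m^*).
\end{equation}
A point of $U\cap E$ lies in some $G_j$, or in the tube of a wall away from
the transition intervals, where it is mapped into $\Omega^*$. So we also
have
\begin{equation}\label{good2}
U\cap E\subset W^*\cup B^*.
\end{equation}

\medskip\noindent
{\bf 6. Filling the holes.} For small $w$, removing $E$ from a face leaves
a simply connected domain, which we call a thin or thick {\em hole}. We
extend the model over the holes with the following lemma.

\begin{lem}\label{faber}
Let $H$ be a bounded Jordan domain with analytic boundary, let
$\zeta\in H$, and let $p$ be a nonconstant rational function without poles
in $\overline H\setminus\{\zeta\}$. Then there are rational functions
$F_n$, whose only pole is $\zeta$, such that $p_n=p+F_n$ has the following
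properties.
\begin{itemize}
\item[$(a)$] $F_n\to0$ locally uniformly outside $\overline H$, and
$p_n\to\infty$ locally uniformly in $H$.
\item[$(b)$] If $z_n\neq\zeta$ are critical points of $p_n$ tending to
$z\in\overline H$ along a subsequence, then $z\in\partial H$ and
$p_n(z_n)\to p(z)$.
\item[$(c)$] If a point outside $\overline H$ is joined to $\partial H$ by
an arc on which $|p|>R^*$, then for large $n$ it is joined to $\zeta$ by an
arc on which $|p_n|>R^*$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\psi$ map $H$ conformally onto the exterior of the unit disc, with
$\psi(\zeta)=\infty$. It extends univalently across $\partial H$. Let $F_n$
be the principal part of $\psi^n$ at $\zeta$; these are the Faber
polynomials in the variable $1/(z-\zeta)$. Apply Cauchy's formula on the
curves $|\psi|=r$, with $r<1$ close to $1$. It shows that $F_n\to0$ locally
uniformly outside $\overline H$, and that $F_n-\psi^n$ and its derivative
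tend to $0$ uniformly on a neighbourhood of $\overline H$.

On this neighbourhood $|p|+|p'/\psi'|\leq c|\psi|^k$ for some $c$ and $k$,
and $1/\psi'$ is bounded. This gives $(a)$. At a critical point
$z_n\neq\zeta$ we obtain $n|\psi(z_n)|^{n-1}\leq c'|\psi(z_n)|^k$. Hence
$|\psi(z_n)|<1$ and $\psi(z_n)^n\to0$, which gives $(b)$.

For $(c)$, let $y$ be the first point of the arc on $\partial H$. Choose
$\theta_n\to\arg\psi(y)$ with $n\theta_n\equiv\arg p(y)$ modulo $2\pi$. For
small $\delta>0$ consider the curve $\psi=te^{i\theta_n}$,
$t\geq1-\delta$. Where $t\leq1+\delta$, the value $p$ is close to $p(y)$
and $\psi^n$ has the same argument as $p(y)$. Where $t\geq1+\delta$, the
value $p_n$ is large. So $|p_n|>R^*$ on the whole curve for large $n$. Its
initial point can be joined to the given arc outside $\overline H$, where
$(a)$ applies.
\end{proof}

By adding the functions $F_n$, the lemma applies in the same way to
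finitely many domains with disjoint closures.

Choose a point $\zeta_H$ in each hole $H$. By Runge's theorem \cite{Gai}
there is a rational function $p$ for which $p-g$ is as small as we please
near $E$, and whose only poles, apart from those of $f$ in $K$, are among
the $\zeta_H$ and $\infty$. The critical values which $p$ takes on $E$ are
of three kinds:
\begin{equation}\label{kinds}
\text{in } G,\qquad \text{in }\inter U,\qquad
\text{within $o(w)$ of a critical value of } f|_K.
\end{equation}
The first kind comes from the tubes, the second from points near
$\partial K$, and the third from the rest of $K$, where $g=f+o(w)$. Here
distances are spherical. Moreover, $p$ maps the boundaries of the thick
holes into $G$, and those of the thin holes into $G\cup\inter U$.

We fill the thin holes first. In each thin hole $H$ choose a Jordan domain
$H'\ni\zeta_H$ with analytic boundary and $\overline{H'}\subset H$. Take it
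so large that $p(\overline H\setminus H')\subset G\cup\inter U$, and that
the following holds.
\begin{itemize}
\item[$(**)$] Each edge of the face which is a wall or has colour $0$
contains a point, at which $\varphi=a_0$, that is joined to $\partial H'$
by a short arc on which $|p|>R^*$.
\end{itemize}
Apply Lemma~\ref{faber} to these domains with large $n$, and call the
result $\tilde p$. Let $A$ be the finite set of critical values which
$\tilde p$ takes on $K^*$ outside the thick holes. By Hurwitz's theorem and
Lemma~\ref{faber}$(b)$, the points of $A$ are again of the kinds
\eqref{kinds}.

Now choose domains $H'$ in the thick holes in the same way, with
$\tilde p(\overline H\setminus H')\subset G$ and with $(**)$. We also
require that $H'$ contain $A\cap H$ and a neighbourhood of $P\cap H$, the
latter independent of $w$. Apply Lemma~\ref{faber} to $\tilde p$ and these
domains with large $n$. The result is $f^*$. It is as close to $g$ on $E$
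as we please, so \eqref{good} and \eqref{good2} hold.

\medskip\noindent
{\bf 7. Verification.} The end of $\rho_j$ on $\partial K^*$ lies in
$B_j^*$ by \eqref{good}, which gives (A1). The circle $\partial K^*$ is a
wall, and this gives (A2).

To prove (A3), note that the critical values of $f^*|_{K^*}$ lie in $G$ or,
for large $n$, arbitrarily close to $A$. We have $G\subset W^*\cup B^*$. A
point of $A\cap U$ does not lie in a thin hole. If it lies in a thick hole,
then it lies in $H'$, and a neighbourhood of it is mapped into $\Omega^*$.
If it lies in $E$, then \eqref{good2} applies. In that case it is outside
the closures of the $H'$, so a neighbourhood independent of the last $n$
lies in $W^*\cup B^*$ as well.

There remain the points within $o(w)$ of a critical value $v$ of $f|_K$. If
$v\in B$, they lie in $G$. If $v\in W$, their orbits follow that of $v$ to
within $o(w)$ until they come near a point of $P\cap\Omega$. There they are
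in $\Omega^*$ or in a domain $H'$, so they belong to $W^*$. This proves
(A3).

For (A4), let $W_0$ be the component of $W^*$ containing $\Omega^*$. The
strands of colour $0$ lie in $W^*$. By $(**)$ and Lemma~\ref{faber}$(c)$,
the pole $\zeta_H$ of a face is joined in $W^*$ to each adjacent strand of
colour $0$, and to the pole of each face that lies across a wall. If the
face borders $\partial K^*$, it is joined to $\Omega^*$.

It remains to pass between faces separated by a strand of nonzero colour.
We may do this outside the circle $|z|=R+\eta$, since every face inside
that circle borders it. The two faces then border the two sides of a band.
By (S3), these sides are connected with each other through strands of
colour $0$ and $\Omega^*$. Hence all $\zeta_H$, and all strands of colour
$0$, lie in $W_0$.

The final piece removed from $\pi_q$ is mapped by $f^*$ into $G_0$, and it
joins $q$ to a strand of colour $0$. Thus $W_0$ contains all poles of
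$f^*$. If $f^*(z)\in W_0$, join $f^*(z)$ to $\infty$ in $W_0$ and lift this
path from $z$. The lift lies in $W^*$ and ends at a pole, so $z\in W_0$.
Therefore $W^*=W_0$.

For (A5), let $j\neq i$, and close up $\lambda_j$ by an arc in $\Omega^*$.
The resulting curve lies in $W^*$. Pushes are homotopies which avoid the
fixed points, so its winding number about $a_j^*$ differs from those about
the other fixed points. Hence $X_j^*$ differs from the other components.
Thus $(f^*,K^*)$ is admissible.

Statement $(a)$ of the Proposition holds if $w$ is small and the
approximations are close. The path from $z_0$ found in part~1 lies in $K$
and is mapped by $f^*$ into $G_i$. It ends at $a_i$ or at the end $x$ of
$\mu\subset G_i$. This gives $(b)$.

Finally, each given disc contains a short cross-section of the band of
$\rho_i$. Its two ends have colour $0$ and so lie in $W^*$. The passage of
$\rho_i$ which it meets is a crosscut of $K$ in $B_i^*$. This crosscut
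meets the cross-section exactly once, and hence separates its ends. This
proves $(c)$ and completes the proof.~\hfill$\Box$

\section{Remarks}\label{remarks}

\noindent
{\bf 1}. The curves $\rho_j$ start out towards $\infty$, but the pushes may
carry them back through $K$. This cannot be avoided. If $\infty$ is
accessible from a completely invariant domain, then so is every pole, as
one sees by lifting the end of an access. Three such domains, together with
$\infty$ and two poles, would give a copy of the graph $K_{3,3}$ in the
sphere. For functions with finitely many singular values, $\infty$ is
accessible from both domains \cite{BKL,BE}, and the proof of the Jordan
curve theorem in \cite{BE} relies on this.

\medskip\noindent
{\bf 2}. Baker \cite{Bak} stated that a transcendental entire function has
at most one completely invariant domain. Duval found a gap in the proof,
and Rempe-Gillen and Sixsmith \cite{RS} showed that the argument cannot be
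repaired. Our method places a pole in every hole, so it leaves this
question open.

\end{document}
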